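\documentclass{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prp}[theorem]{Property}
\newtheorem{question}[theorem]{Question}

\title{The Page-Number of Upward Planar Graphs Grows\\ Between $\log^{1-o(1)}n$ and $\log^{3+o(1)}n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A directed acyclic graph has page-number at most $k$ if, for some topological order, its edges can be split into $k$ classes none of which contains two edges with alternating endpoints. In 1989, Nowakowski and Parker asked how large the page-number of a planar poset can be. For $n$-vertex upward planar graphs, Jungeblut, Merker, and Ueckerdt proved a lower bound of $5$ and an upper bound of $O(n^{2/3}\log^{2/3}n)$ [\emph{SODA} 2022]. We prove that the answer is $(\log n)^{\Theta(1)}$ for both classes. Every upward planar graph has page-number $O(\log^3 n\log\log n)$, and some planar posets have page-number $\Omega(\log n/\log\log n)$. The lower bound holds even for bounded degree and bounded treewidth.
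\end{abstract}

\section{Introduction}

A \emph{book embedding} of a graph consists of a linear order of its vertices and a partition of its edges into \emph{pages}, where two edges of one page may not have alternating endpoints. Four pages are enough for every planar graph~\cite{Yan}. For a directed acyclic graph (DAG), the order has to be topological, and the least possible number of pages is the \emph{page-number} of the DAG. Planarity alone then gives no useful bound, as planar DAGs may need linearly many pages~\cite{HP}.

The natural directed analogues of planar graphs are the \emph{upward planar graphs}, which can be drawn without crossings so that every edge rises from its tail to its head. Those without transitive edges are the \emph{planar posets}. The recognition problem is well understood. Deciding whether $k$ pages suffice for a DAG is NP-complete for $k\ge3$~\cite{Bin}, and Bekos, Da~Lozzo, Frati, Gronemann, Mchedlidze, and Raftopoulou~\cite{Bek} proved NP-completeness for $k=2$, already for planar posets. Much less is known about the number of pages that these graphs may need.

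\begin{question}[Nowakowski and Parker~\cite{NP}; see also~\cite{FFR,JMU}]\label{q:main}
Is the page-number of planar posets, or of upward planar graphs, bounded? If not, how fast does it grow with the number $n$ of vertices?
\end{question}

Da~Lozzo, Frati, and Rutter~\cite{DFR} single out boundedness as the main open problem of the area. Frati, Fulek, and Ruiz-Vargas~\cite{FFR} obtained sublinear bounds in special cases. The closest work to ours is by Jungeblut, Merker, and Ueckerdt~\cite{JMU}, who proved the general upper bound $O(n^{2/3}\log^{2/3}n)$ and constructed an upward planar graph that needs five pages. For planar posets, Hung~\cite{Hung} gave an example that needs four. Directed $2$-trees, which need not be upward planar, have unbounded page-number~\cite{JMU2}.

\medskip\noindent\textbf{Our contribution.} We answer Question~\ref{q:main} up to the exponent of the logarithm. In Section~\ref{sec:upper}, we embed every upward planar graph in $O(\log^3n\log\log n)$ pages. Given an upward planar drawing, the embedding is found in expected polynomial time, so the page-number that is NP-hard to compute by~\cite{Bek} can be approximated within a polylogarithmic factor. In Section~\ref{sec:lower}, we construct planar posets that need $\Omega(\log n/\log\log n)$ pages. We also show that the number of pages for upward planar graphs stays unbounded when queues are allowed as pages. Section~\ref{sec:prelim} collects the known results that we use, and Section~\ref{sec:concl} discusses the remaining gap.

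Several ideas have earlier sources. The upper bound uses coalescing walks and their duals, which go back to Arratia~\cite{Arr} and T\'oth and Werner~\cite{TW}; Borga and Maazoun~\cite{BM} relate such walks to orders and to bipolar orientations. It also uses the counting of pivotal variables behind Russo's formula~\cite{Rus}, and weights in the manner of heavy paths~\cite{ST}. The lower bound forces an order with a ladder, like the fences of~\cite{JMU}, and applies the Erd\H{o}s--Szekeres theorem to many copies of a gadget, as in~\cite{DEHMW,JMU2}.

\section{Preliminaries}\label{sec:prelim}

An edge $uw$ is directed from its \emph{tail} $u$ to its \emph{head} $w$. It is \emph{transitive} if another directed path leads from $u$ to $w$. Given a topological order, two edges \emph{cross} if they have four distinct, alternating endpoints. A \emph{$k$-twist} is a set of $k$ pairwise crossing edges. Logarithms are binary, except for $\ln$. A $k$-twist requires $k$ pages, and Davies' bound for circle graphs gives an approximate converse.

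\begin{theorem}[Davies~\cite{Dav}]\label{thm:davies}
If the largest twist of a vertex order has size at most $k$, where $k\ge2$, then the edges can be partitioned in polynomial time into at most $2k\log k+2k\log\log k+10k$ pages.
\end{theorem}

An \emph{$st$-planar graph} is a DAG with one source and one sink that has a planar drawing with both on the outer face. A \emph{visibility representation} of a DAG maps the vertices to disjoint horizontal segments. It maps each edge $uw$ to a vertical segment that goes up from the segment of $u$ to that of $w$ and meets the segment of no other vertex.

\begin{theorem}[\cite{DT,Kel,TT}]\label{thm:st}
A DAG is upward planar if and only if it is a spanning subgraph of an $st$-planar graph. Every $st$-planar graph has a straight-line upward planar drawing and a visibility representation. A visibility representation of an upward planar graph can be computed in polynomial time from an upward planar drawing.
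\end{theorem}

We use the Erd\H{o}s--Szekeres theorem in the following form: a sequence of $r$ distinct numbers with no increasing subsequence of length $k$ has a decreasing subsequence of length at least $r/k$.

\section{Upper Bound for Upward Planar Graphs}\label{sec:upper}

Let $G$ be an upward planar graph with $n\ge2$ vertices. We sweep $G$ from left to right and let every vertex leave behind a particle. Particles merge but never pass each other, so they define a topological order. A large twist can occur only if some particle passes through many edges whose endpoints' particles fail to merge with it in time. We therefore fix the routes of the particles recursively, and give the particles on both sides of a route a small drift towards it.

\paragraph{Sweeps.} Move a vertical line across a visibility representation of $G$. Keep the bottom-to-top \emph{list} of the vertices that it meets, with a dummy vertex $\bot$ in front and a dummy vertex $\top$ at the end. At each abscissa, first \emph{insert} the vertices that start there, then \emph{test} the edges that lie there, and then \emph{delete} the vertices that end there, one at a time. This gives $m\le5n$ steps, where step $x$ leads from time $x$ to time $x+1$, for $0\le x<m$. Every vertex of $G$ is inserted once and deleted once. Every edge $uw$ is tested once, at a moment when $w$ directly follows $u$ in the list. We call any sequence of steps with these properties a \emph{sweep}.

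\paragraph{Flows.} The \emph{states} at a given time are the listed vertices and the gaps between consecutive ones, ordered from bottom to top. We write $v^+$ for the gap directly above $v$. There are at most $2n+3$ states at any time. A \emph{flow} is a set of edges, called \emph{open}. Given a flow, each step maps states to states as follows.
\begin{itemize}
\item The deletion of a vertex $v$ that directly follows $u$ maps $v$ and $v^+$ to $u^+$.
\item The test of an open edge $uw$ maps $u^+$ to $w$.
\item In all other cases, including insertions, a state is mapped to the state with the same name.
\end{itemize}
A \emph{trajectory} $\rho$ is a sequence of states $\rho(x)$, over an interval of time, that follows these maps. The trajectory \emph{of a vertex} $v$ starts in state $v$ when $v$ is inserted. The rules directly imply three facts.
\begin{itemize}
\item[(F1)] Each map is non-decreasing in the state and in the set of open edges.
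\item[(F2)] If $\rho$ and $\rho'$ are trajectories, possibly of different flows, then $\rho(x)>\rho'(x)$ implies $\rho(x+1)\ge\rho'(x+1)$.
\item[(F3)] While a vertex $v$ is listed, a trajectory is either always $>v$ or always $\le v$.
\end{itemize}

Let $uw$ be tested in step $x$. A trajectory $\rho$ \emph{visits} $uw$ if it includes this step and $\rho(x)\in\{u^+,w\}$. The edge is then \emph{loose} for $\rho$ at a time $y>x$ if the trajectory of $u$ or that of $w$ differs from $\rho$ at time $y$.

\begin{prp}\label{p:twist}
Suppose that, in some flow, no trajectory has more than $\Lambda$ pairwise disjoint loose edges at any time $y<m$. Then $G$ has a topological order in which every twist has size at most $2\Lambda+3$.
\end{prp}
\begin{proof}
The \emph{position} of a vertex that has been inserted is the current state of its trajectory. We maintain a linear order of these vertices such that positions are non-decreasing along it, and every listed vertex $v$ is the last vertex with position $v$. A new vertex is placed directly after all vertices of smaller position. Tests and deletions preserve the invariant. The final order extends every list, so it is topological.

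Consider a $k$-twist, and let $f$ be its first tested edge. Some endpoint $p$ of $f$ lies strictly between the endpoints of at least $(k-1)/2$ edges of the twist. By the invariant, the trajectory $\rho$ of $p$ visits all of these edges. Let $uw$ be the last of them to be tested, say in step $y$. Each of the others has an endpoint before $u$ or after $w$. At time $y$ that endpoint has a position $\le u$ or $>w$, whereas $\rho(y)\in\{u^+,w\}$. So the others are loose at time $y$, and $(k-1)/2-1\le\Lambda$.
\end{proof}

\paragraph{Backward trajectories.} A \emph{cut} is the place directly above a state. Thus every cut lies either directly above a listed vertex or directly below a listed vertex other than $\bot$. A \emph{backward trajectory} of a flow is a sequence of cuts $\lambda(x)$ such that a state at time $x$ is below $\lambda(x)$ if and only if its image is below $\lambda(x+1)$. By (F1), each choice of the last cut determines a backward trajectory. A vertex stays on one side of $\lambda$ while it is listed. We say that $\lambda$ \emph{visits} an edge if it separates its endpoints when the edge is tested.

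Going back in time, a cut moves as follows. Undoing the insertion of a vertex $v$ that directly precedes $w$ sends both cuts next to $v$ to the cut directly below $w$. Undoing the test of an open edge $uw$ sends the cut directly below $w$ to the cut directly above $u$. In all other cases a cut stays next to the same vertex, on the same side.

These are the forward rules of the \emph{rotated} sweep, in which time, all lists, and all edges are reversed. The cut directly above $v$ plays the role of the state $v$, and the cut directly below $v$ that of the state $v^+$. Hence rotation exchanges trajectories with backward trajectories, preserves visits, and exchanges above with below.

\paragraph{Random flows.} Put
\[
\nu=m(2n+3),\qquad D=3\lceil\log\nu\rceil+7(\lceil\log m\rceil+1),\qquad M=8D+8 ,
\]
so that $D$ and $M$ are $O(\log n)$. Give the vertices independent uniform labels from $\{1,\dots,M\}$. For an integer $\theta$, a vertex is \emph{$\theta$-active} if its label is at most $\theta$. In the flow of \emph{level} $\theta$, an edge is open if both endpoints are $\theta$-active. The trajectories of this flow are the \emph{$\theta$-trajectories}. By (F1), raising the level can only raise a trajectory. The next property is the only probabilistic ingredient.

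\begin{prp}\label{p:touch}
There is $K=O(\log^2n)$ such that the following holds with probability at least $1/2$. Let $\theta\ne\theta'$ be levels in $[M/4,3M/4]$. Let $\rho$ be a $\theta$-trajectory and $\lambda$ a backward $\theta'$-trajectory on the same time interval, with $\rho$ always on the same side of $\lambda$. Then at most $K$ pairwise disjoint edges are visited by both $\rho$ and $\lambda$.
\end{prp}
\begin{proof}
It suffices to treat the following two cases, for the sweep and for its rotation:
\begin{center}
(i) $\theta>\theta'$ and $\rho$ is below $\lambda$;\qquad (ii) $\theta<\theta'$ and $\rho$ is above $\lambda$.
\end{center}
Indeed, rotation turns the other two cases into these. Fix the sweep, the interval $[a,b]$, the two levels, the state $q=\rho(a)$, and the cut $\lambda(b)$. Let $z$ be the state directly below $\lambda(b)$. Let $\mathcal E$ be the event that $\rho$ stays on the stated side of $\lambda$. Call a state \emph{low} or \emph{high} according as it is below or above $\lambda$.

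We first determine $\lambda$, going back from time $b$. The test of an edge $uw$ can move $\lambda$ only if $\lambda$ is directly below $w$. In that case we \emph{inspect} whether $w$ is $\theta'$-active and, only if it is, whether $u$ is $\theta'$-active. Condition on the outcomes of all inspections. The labels are still independent, and those of uninspected vertices are still uniform.

Call a vertex \emph{good} if it is $\theta$-active in case (i), and if it is not $\theta$-active in case (ii). Every vertex is good with probability at least $1/M$, and an uninspected vertex is good with probability at least $1/4$. The \emph{near} endpoint of an edge is its tail in case (i) and its head in case (ii). The other endpoint is \emph{far}. Let $H$ be the set of edges that are visited by $\lambda$ and have neither $q$ nor $z$ as an endpoint.

Suppose that $\rho$ visits an edge $e$ with near endpoint $v$. We claim that each of the following excludes $\mathcal E$.
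\begin{itemize}
\item[(a)] Some edge of $H$ has near endpoint $v$, and both its endpoints are good.
\item[(b)] Some edge of $H$ has near endpoint $v$, and $v$ is inspected and good.
\item[(c)] Just before the test of $e$, $\rho$ is in the gap between the endpoints of $e$. Moreover, $v$ is $\theta$-active, and the far endpoint of $e$ is good and is the far endpoint of an edge of $H$.
\end{itemize}

Consider case (i). By (F3), $\rho$ is above $v$ while $v$ is listed. So $\rho$ is high after the test of any edge $vw$ that is open at level $\theta$ and has a high head. Condition (a) provides such an edge. In (b), the vertex $v$ is low, so it was inspected as the tail of an edge whose head is high and $\theta'$-active. That edge is open at level $\theta$. In (c), the edge $e$ itself is open and has a high head.

Consider case (ii). First, $\mathcal E$ fails if at some time $\rho\le u^+$ for a good low vertex $u\ne z$. Indeed, the $\theta$-trajectory from $u^+$ rests there until $u$ is deleted or time $b$ is reached. In the former case, $u^+$ has the same image as $u$, which is low. In the latter case, $u<z$, so $u^+$ is low at time $b$. This settles (c). In (a) and (b), we have $\rho\le v$ by (F3). Since $v\ne q$ and no edge into $v$ is open at level $\theta$, in fact $\rho<v$ while $v$ is listed. In (a), this gives $\rho\le u^+$ at the test of the given edge $uv\in H$. In (b), the vertex $v$ is high, so it was inspected at a moment when $\lambda$ was directly below it. At that moment $\rho$ is low. The claim follows.

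We now determine $\rho$, going forward and \emph{exposing} vertices, that is, revealing whether they are $\theta$-active. At the test of an edge visited by $\rho$, with near endpoint $v$ and far endpoint $v'$, we do the following.
\begin{enumerate}
\item If $v$ is unexposed, expose it. If $v$ is inspected and is the near endpoint of an edge of $H$, this exposure is a \emph{trial}. If $v$ is uninspected and some edge of $H$ has near endpoint $v$ and an unexposed far endpoint, expose one such far endpoint together with $v$; the pair is a trial. Nothing is done here if $v$ was already exposed.
\item If $\rho$ is in the gap, $v$ is $\theta$-active, and $v'$ is unexposed, expose $v'$. This is a trial if $v'$ is the far endpoint of an edge of $H$.
\end{enumerate}
These exposures determine every move of $\rho$. A trial \emph{succeeds} if its one or two vertices are good. Given the past, this has probability at least $1/(4M)$, and by the claim it excludes $\mathcal E$. So the probability that $\mathcal E$ holds and there are at least $r$ trials is at most $\exp(-r/(4M))$.

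Every edge of $H$ visited by $\rho$ has an endpoint in a trial. To see this, let $v$ and $v'$ be its near and far endpoints. By (F3), no vertex is the near endpoint of one edge visited by $\rho$ and the far endpoint of another. So if $v$ is in no trial, it was exposed as a near endpoint in operation~1, and $v'$ was already exposed at that moment. But $v'$ can be exposed only in a trial.

With fewer than $r$ trials, the edges visited by both $\rho$ and $\lambda$ are therefore covered by $K=2r+2$ vertices. At the start we fixed one of at most $C=2(m+1)^2M^2(2n+3)^2$ choices. The union bound with $r=\lceil4M\ln(2C)\rceil$ completes the proof.
\end{proof}

From now on, fix labels for which the conclusion of Property~\ref{p:touch} holds.

\paragraph{Boxes.} A \emph{node} is a pair $(x,q)$, where $x<m$ and $q$ is a state at time $x$. There are at most $\nu$ nodes. We will assign a level to each of them. In the \emph{final flow}, the edge $uw$ tested in step $x$ is open if it is open at the level of $(x,u^+)$. Thus a \emph{final trajectory} leaves each node according to the level of that node.

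A \emph{falling box} consists of a time interval $[a,b]$ with $a<b$, a level $\theta$, and two boundaries.
\begin{itemize}
\item The \emph{wall} $W$ is a final trajectory on $[a,b]$. Its nodes before time $b$ have already been assigned levels, all at least $\theta$.
\item The \emph{ridge} $\lambda$ is a backward trajectory on $[a,b-1]$ that has level at least $\theta$ and lies above $W$.
\end{itemize}
The nodes of the box are the nodes $(x,q)$ with $a\le x<b$ and $W(x)<q<\lambda(x)$. Those with $x=a$ are its \emph{entries}. We identify a box $B$ with its set of nodes and write $|B|$ for their number. By (F1), a trajectory of level at most $\theta$ that is below $\lambda$ stays below $\lambda$, and once it is $\le W$ it stays $\le W$.

A \emph{rising box} is defined in the same way, with the order of the states and the order of the levels reversed. We describe everything for falling boxes. The arguments for rising boxes are their mirror images.

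The \emph{root} is the falling box on $[0,m]$ of level $M/2$ whose wall stays at $\bot$, with all its nodes assigned level $M/2$, and whose ridge stays above $\top$. We split boxes in two ways, discarding empty boxes, until all nodes have a level.

\paragraph{Time split.} A non-empty box without entries has $b-a\ge2$. We split it at $c=\lfloor(a+b)/2\rfloor$ into a \emph{left} box on $[a,c]$ and a \emph{right} box on $[c,b]$. Both keep the level, the wall, and the ridge.

\paragraph{Link split.} A box with entries is split at one of them, chosen as described later. Let $\rho$ be the $(\theta-1)$-trajectory from this entry. Let $d$ be the first time with $\rho(d)=W(d)$, or $d=b$ if there is none. By (F2), the pairs $(x,\rho(x))$ with $a\le x<d$ are nodes of the box. They form a \emph{link}, and we assign them level $\theta-1$. Then $W'=\max(\rho,W)$ is a final trajectory, which follows $\rho$ up to time $d$ and $W$ afterwards.

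Let $\lambda'$ be the backward $\theta$-trajectory on $[a,d-1]$ that ends directly below $\rho(d-1)$. A $\theta$-trajectory that starts on $\rho$ stays $\ge\rho$, and one that starts on $W$ stays $\le W$. Hence $\lambda'$ runs between $W$ and $\rho$. The nodes outside the link are thus partitioned into the following three boxes.
\begin{center}
\begin{tabular}{llllll}
box & kind & interval & level & wall & ridge\\\hline
\emph{inner} & falling & $[a,d]$ & $\theta$ & $W$ & $\lambda'$\\
\emph{middle} & rising & $[a,d]$ & $\theta$ & $\rho$ & $\lambda'$\\
\emph{outer} & falling & $[a,b]$ & $\theta-2$ & $W'$ & $\lambda$
\end{tabular}
\end{center}

Whichever entries are chosen, a particle in a box reaches the wall no later than it would at the level of the box.

\begin{prp}\label{p:box}
Let $z$ be a node of a falling box with interval $[a,b]$, level $\theta$, and wall $W$. Let $F$ be the final trajectory and $P$ the $\theta$-trajectory from $z$.
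\begin{enumerate}
\item $F$ stays in the box until it meets $W$ or reaches time $b$.
\item $F(y)\le\max(P(y),W(y))$ for $y=b$ and for every $y\le b$ with $P(y)\le W(y)$.
\end{enumerate}
\end{prp}
\begin{proof}
We prove this together with its mirror image, by induction from the leaves of the recursion. Recall that final trajectories never pass each other. Let $y$ be as in the second statement.

Consider a time split at $c$. If $z$ is in the right box, induction applies directly. Otherwise induction covers the times up to $c$ and gives $F(c)\le\max(P(c),W(c))$. If $F(c)=W(c)$, then $F$ follows $W$ from there on. If not, then $W(c)<F(c)\le P(c)<\lambda(c)$, so $F$ enters the right box. The $\theta$-trajectory from this entry stays $\le P$, and induction applies again.

Consider a link split. There are four cases.
\begin{itemize}
\item If $z$ is on the link, then $F=\max(\rho,W)$ and $\rho\le P$.
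\item If $z$ is in the inner box, induction covers the times up to $d$. If $d<b$, then $F$ lies between $W$ and $W'$, which coincide from time $d$ on.
\item If $z$ is in the middle box, then $F$ joins the link by time $d-1$, because this box has no node at that time. Moreover $P(d-1)\ge\rho(d-1)>W(d-1)$. Hence $y\ge d$, and $F(y)=W'(y)\le\max(P(y),W(y))$.
\item If $z$ is in the outer box, then $F$ stays there until it meets $W'$ or reaches time $b$. Let $P'$ be the $(\theta-2)$-trajectory from $z$. Both $P'$ and $\rho$ are $\le P$. So $y=b$ or $P'(y)\le W'(y)$, and induction gives $F(y)\le\max(P'(y),W'(y))\le\max(P(y),W(y))$.\qedhere
\end{itemize}
\end{proof}

\paragraph{Choosing the entries.} After a time split, we process the left box completely before the right box. The \emph{weight} $\omega(z)$ of an entry $z$ of the right box is one plus the number of nodes of the left box whose final trajectories pass through $z$. The entries of the root have weight $1$. The link splits that remove the entries of the root, or of a right box, form a \emph{stage}. A stage has two parts.

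In the \emph{first part}, we split at the entry farthest from the wall, and repeat this in the inner box as long as it has entries. None of the resulting outer boxes has entries.

In the \emph{second part}, we treat each resulting middle box $B$ that has entries. Let $\omega(B)$ be the total weight of its entries. Define a measure $\mu$ by giving each node of $B$ mass $1/|B|$, and each entry $z$ additional mass $\omega(z)/\omega(B)$. Thus $\mu(B)=2$. Consider a box with entries that is obtained from $B$ by $j\ge0$ link splits. Among the entries for which the outer box would have measure at most $2^{-\lfloor j/3\rfloor}$, we split at the one nearest to the wall. If there is no such entry, we split at the entry farthest from the wall.

\begin{prp}\label{p:half}
Every box with entries that is obtained from $B$ by $j$ link splits has measure at most $2^{1-\lfloor j/3\rfloor}$.
\end{prp}
\begin{proof}
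Let $\mu(B_0)\le2S$, and suppose that three splits with threshold $S$ lead from $B_0$ through $B_1$ and $B_2$ to a box $B_3$ that has entries and measure greater than $S$. It suffices to derive a contradiction.

By the rule, an outer box has measure at most $S$ or has no entries. So $B_1,B_2,B_3$ are inner or middle boxes, and $B_0,B_1,B_2$ have the same level $\theta$. Two of these, $B_i$ and $B_l$ with $i<l$, are of the same kind, say falling. The entry $z$ at which $B_l$ is split lies below the entry at which $B_i$ was split. By the rule, the nodes of $B_i$ above the $(\theta-1)$-trajectory from $z$ have measure greater than $S$. But $B_{l+1}\subseteq B_i$ lies below this trajectory, so $\mu(B_{l+1})<S$.
\end{proof}

\begin{prp}\label{p:count}
All levels used in the construction lie in $[M/4,3M/4]$, and every final trajectory meets at most $2D$ links.
\end{prp}
\begin{proof}
Say that a link split \emph{affects} a node $z$ if it is applied to a box containing $z$, unless it belongs to the first part of a stage and puts $z$ in the inner box. In a stage, at most one split of the first part affects $z$. Suppose that $J\ge1$ splits of the second part affect $z$, and that the last one is applied to a box of measure $\eta$. Property~\ref{p:half} gives $\eta\le2^{1-\lfloor(J-1)/3\rfloor}$. So the number of splits of the stage that affect $z$ is at most
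\begin{equation}\label{eq:stage}
J+1\le3\log(1/\eta)+7 .
\end{equation}

Let $R$ be the box with which the stage starts. Let $R'$ be the box containing $z$ at its end, or $R'=\{z\}$ if $z$ has been put on a link. Then $\eta\ge|R'|/|R|$. A node takes part in at most $\lceil\log m\rceil+1$ stages, and the terms $\log(|R|/|R'|)$ sum to at most $\log\nu$. Hence at most $D$ splits affect $z$. Only these splits change the level of the box containing $z$, each by at most $2$. All levels are therefore within $2D+2=M/4$ of $M/2$.

Now let $F$ be the final trajectory from a node $z_0$ of the root. Consider the time splits that put $z_0$ in the left box and in which $F$ enters the right box. Let $z_1,\dots,z_r$ be the corresponding entries in order of time, so $r\le\lceil\log m\rceil$. By Property~\ref{p:box}, a trajectory that leaves one of the three boxes of a link split either follows the link or leaves the parent box. From the inner box, it leaves the parent box. Also, a box that has $z_i$ as an entry never undergoes a time split. By induction on the recursion, every link met by $F$ is thus created by a split that affects one of $z_0,\dots,z_r$, where for $i\ge1$ only the stage in which $z_i$ is an entry counts.

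For $i\ge1$, let $\Omega_i=\omega(B)$ if the first part of that stage puts $z_i$ in a middle box $B$. Otherwise it puts $z_i$ on a link, and we let $\Omega_i=\omega(z_i)$. By~\eqref{eq:stage}, at most $3\log(\Omega_i/\omega(z_i))+7$ splits of the stage affect $z_i$.

The final trajectories from all entries of a middle box join its wall before the box ends. So the trajectories from the $\Omega_i$ nodes counted here all merge with $F$ before $z_{i+1}$. These nodes lie in the left box of the time split that defines $z_{i+1}$, and hence $\Omega_i\le\omega(z_{i+1})$. Since $\Omega_r\le\nu$, the bounds for $z_1,\dots,z_r$ sum to at most $3\log\nu+7r\le D$.
\end{proof}

\begin{prp}\label{p:link}
Let $\rho$ be a link with nodes at times $a,\dots,d-1$, and let $a\le y<d$. In the final flow, $\rho$ has at most $3K$ pairwise disjoint loose edges at time $y$.
\end{prp}
\begin{proof}
Suppose that $\rho$ was created in a falling box with level $\theta$ and ridge $\lambda$, so it has level $\theta-1$. On $[a,y]$, let $\lambda_1$ be the backward $(\theta-2)$-trajectory that ends directly above $\rho(y)$, and let $\lambda_2$ be the backward $\theta$-trajectory that ends directly below $\rho(y)$. By (F1), $\rho$ stays below $\lambda$ and $\lambda_1$ and above $\lambda_2$. None of these three has level $\theta-1$. By Property~\ref{p:touch}, it suffices to show that each loose edge is visited by one of them.

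Let $\rho$ visit $uw$ in step $x<y$, and suppose that none of the three visits $uw$. Then $w$ is below $\lambda$, so $(x,w)$ is on the link or in the outer box. As $w$ is below $\lambda_1$, its $(\theta-2)$-trajectory is $\le\rho(y)$ at time $y$. By Property~\ref{p:box}, the final trajectory of $w$ is on $\rho$ at time $y$.

As $u$ is above $\lambda_2$, its $\theta$-trajectory is $\ge\rho$ at time $y$, and hence also at time $d-1$. So $(x,u)$ is above $\lambda'$ and belongs to the middle box. By the mirror image of Property~\ref{p:box}, the final trajectory of $u$ is on $\rho$ at time $y$. Thus $uw$ is not loose.
\end{proof}

\noindent These properties combine into the upper bound.

\begin{theorem}\label{thm:upper}
Every $n$-vertex upward planar graph has a topological order in which all twists have size $O(\log^3n)$, and has page-number $O(\log^3n\log\log n)$. Given an upward planar drawing, such a book embedding can be computed in expected polynomial time.
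\end{theorem}
\begin{proof}
Consider a final trajectory $F$ and a time $y<m$. If $F$ stays at $\bot$, it visits no edge. Otherwise, by Property~\ref{p:count}, its nodes up to time $y$ form at most $2D$ portions of links. Let one portion have its last node at time $y'\le y$. Merged trajectories stay merged, so an edge that is visited in this portion before step $y'$ and is loose at time $y$ is also loose at time $y'$. Step $y'$ tests at most one further edge. By Property~\ref{p:link}, $F$ has at most $2D(3K+1)=O(\log^3n)$ pairwise disjoint loose edges at time $y$. The bounds follow from Property~\ref{p:twist} and Theorem~\ref{thm:davies}.

For any labels, the construction takes polynomial time, and with probability at least $1/2$ the number of pages meets the bound. We draw new labels until it does.
\end{proof}

\section{Lower Bound for Planar Posets}\label{sec:lower}

Fix $k\ge2$ and put $N=4k^4$. We construct a planar poset in which every topological order has a $k$-twist. The notation of this section is independent of that of the previous one.

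\paragraph{Frame gadget.} A \emph{frame} has a directed path, its \emph{backbone}, that runs through
\[
s,\ X_1,\ a',\ a,\ X_2,\ u,\ Y_1,\ c,\ X_3,\ v,\ Y_2,\ b,\ b',\ Y_3,\ t
\]
in this order. The nine lower-case symbols are vertices, and each $X_j$ and $Y_j$ is a block of $2N$ vertices. The frame has seven further edges, called \emph{arcs}:
\[
ab,\quad uc,\quad cv,\qquad sc,\quad a'u,\qquad ct,\quad vb'.
\]
The pair $(X_j,Y_j)$ is the $j$-th \emph{bundle}. Write $X_j=(x_{2N},\dots,x_1)$ and $Y_j=(y_1,\dots,y_{2N})$ in backbone order. The \emph{cells} of the bundle are the quadruples $(x_{2i},x_{2i-1},y_{2i-1},y_{2i})$, for $i=1,\dots,N$.

Let $G_1$ be a frame. To obtain $G_{j+1}$, take a frame and, for each of its $3N$ cells, a copy of $G_j$. Identify the vertices $(s,a,b,t)$ of the top frame of the copy with the cell.

Each $G_j$ is $st$-planar. It is acyclic with source $s$ and sink $t$, and it has the following planar drawing. Draw the backbone on a vertical line. On the left, draw $uc$ and $cv$, around them the copies of the second bundle in nested bands, and around these the arc $ab$. On the right, draw the copies of the first bundle in nested bands between $a'u$ and $sc$, and those of the third bundle between $vb'$ and $ct$. The vertices $s,a,b,t$ appear in this order on the outer face, so by induction each copy can be drawn inside its band.

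\paragraph{Connector gadget.} A \emph{connector} from $x$ to $y$ consists of two new directed paths $p_1\dots p_k$ and $q_1\dots q_k$, the edges $p_iq_i$ for $i=1,\dots,k$, and the edges $xq_1$ and $p_ky$. Let $Q_k$ be obtained from $G_k$ by replacing every backbone edge $xy$ with a connector from $x$ to $y$.

\begin{prp}\label{p:poset}
The graph $Q_k$ is a planar poset. Every topological order of $Q_k$ without a $k$-twist induces a topological order of $G_k$.
\end{prp}
\begin{proof}
A connector has a straight-line upward planar drawing with $x=(0,0)$, $p_i=(i,i)$, $q_i=(i,i+1)$, and $y=(k+1,k+2)$. After shearing and scaling, it fits arbitrarily close to the segment $xy$ in a straight-line upward planar drawing of $G_k$. Hence $Q_k$ is upward planar.

No directed path runs through a connector from $x$ to $y$. So a directed path between vertices of $G_k$ consists of arcs. The arcs form a forest, and thus no arc is transitive. No edge of a connector is transitive within the connector, and a path that leaves it at $y$ cannot return to $x$.

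Finally, if $y$ precedes $x$, then $p_k$ precedes $q_1$, and the edges $p_iq_i$ form a $k$-twist.
\end{proof}

\paragraph{Nests.} Consider a topological order of a DAG. A \emph{nest} of size $r$ is a sequence of disjoint intervals $E_r<\dots<E_1<L_1<\dots<L_r$ of the order. Its \emph{core} is the set of vertices strictly between $E_1$ and $L_1$. To \emph{add} a vertex to an interval means to pass to the smallest interval containing both.

\begin{prp}\label{p:nest}
Consider a nest of size $2k^2r$ in an order without a $k$-twist. Suppose that for each $i$ there is a vertex $z_i$ with an edge from $E_i$ and an edge to $L_i$, and that these vertices are distinct. Then there is a set $I$ of $r$ indices with the following property. After adding $z_i$ to $E_i$ for all $i\in I$, or after adding $z_i$ to $L_i$ for all $i\in I$, the intervals with indices in $I$ form a nest whose core contains the original core.
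\end{prp}
\begin{proof}
Each $z_i$ precedes $L_1$ or follows $E_1$. By symmetry, assume that at least $k^2r$ of them precede $L_1$. For two such indices $i<j$, the edges from $z_i$ to $L_i$ and from $z_j$ to $L_j$ cross if $z_i<z_j$. So there are indices $i_1<\dots<i_{kr}$ with $z_{i_1}>\dots>z_{i_{kr}}$.

Let $g_p\in E_{i_p}$ be the tail of the given edge into $z_{i_p}$, so that $g_1>\dots>g_{kr}$. For $p\ge k$ we have $z_{i_p}\le g_{p-k+1}$, since otherwise the edges with indices $p-k+1,\dots,p$ form a $k$-twist. Thus $z_{i_p}$ comes no later than the end of $E_1$, and it precedes $E_{i_{p-k}}$ if $p>k$. Take $I=\{i_k,i_{2k},\dots,i_{rk}\}$ and add $z_i$ to $E_i$.
\end{proof}

\begin{theorem}\label{thm:lower}
Every topological order of $Q_k$, and every topological order of $G_k$, has a $k$-twist. Both graphs have at most $k^{(4+o(1))k}$ vertices, maximum degree $6$, and treewidth at most $12$. Consequently, there are $n$-vertex planar posets with page-number at least $(\frac14-o(1))\log n/\log\log n$.
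\end{theorem}
\begin{proof}
Suppose that a topological order of one of the two graphs has no $k$-twist. By Property~\ref{p:poset}, every backbone appears in its own order. Hence each bundle defines a nest of size $N$, with $E_i=[x_{2i},x_{2i-1}]$ and $L_i=[y_{2i-1},y_{2i}]$. The \emph{core} of the bundle is the core of this nest, and its \emph{span} is $[x_{2N},y_{2N}]$. An arc \emph{escapes} from the bundle if one endpoint is in the core and the other is outside the span.

We show, for $j=1,\dots,k$, that there is a $j$-twist of arcs all of which escape from one bundle of the top frame of a copy of $G_{k-j+1}$. For $j=k$ this is a contradiction. For $j=1$, take the arc $ab$ and the first bundle of the top frame of $G_k$.

Suppose that we have such a twist $T$ and such a bundle for some $j<k$, and let $C$ be its core. Each cell of the bundle holds a copy of $G_{k-j}$. In the notation of the top frame of the $i$-th copy, $E_i=[s,a]$ and $L_i=[b,t]$. In particular $a'\in E_i$ and $b'\in L_i$.

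Apply Property~\ref{p:nest} to the paths $s\,c\,t$. This leaves $2k^2$ copies. If $c$ was added to the intervals $E_i$, apply the property again to the paths $c\,v\,b'$. Otherwise apply it to the paths $a'\,u\,c$. One copy is left, with an interval $E$ before $C$ and an interval $L$ after $C$. We choose an arc and a bundle of its top frame as follows.
\begin{center}
\begin{tabular}{llllll}
outcome & $E$ & $L$ & new arc & new bundle & its core contains\\\hline
$c,v\in E$ & $[s,v]$ & $[b,t]$ & $ab$ & $(X_3,Y_3)$ & $[v,b']$\\
$c\in E$, $v\in L$ & $[s,c]$ & $[v,t]$ & $ct$ & $(X_2,Y_2)$ & $[u,v]$\\
$c\in L$, $u\in E$ & $[s,u]$ & $[c,t]$ & $sc$ & $(X_2,Y_2)$ & $[u,v]$\\
$c,u\in L$ & $[s,a]$ & $[u,t]$ & $ab$ & $(X_1,Y_1)$ & $[a',u]$
\end{tabular}
\end{center}
In each row the new arc goes from $E$ to $L$. It passes over $C$ and stays within the old span, so it crosses every arc of $T$. By the backbone order, it escapes from the new bundle. The new core contains $C$, and the new span is contained in the old one. So the arcs of $T$ escape from the new bundle as well, which completes the induction.

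There are at most $(3N)^k=(12k^4)^k$ frames, and each has $O(k^5)$ vertices, including its connectors. The vertices $c$ have degree $6$, and all others have smaller degree. For the treewidth, take for each frame the bags consisting of its nine named vertices and of $x_{i+1},x_i,y_i,y_{i+1}$, for each bundle and each $i<2N$. Arranged in a path, they form a tree decomposition of the frame of width $12$. Each cell and each backbone edge lies in a bag, to which we attach the decomposition of the corresponding copy or connector. The last statement follows by taking $k$ as large as $n$ permits and adding isolated vertices.
\end{proof}

A \emph{queue} is a set of edges none of which lies strictly inside another. The \emph{mixed page-number} of a DAG is the least total number of pages and queues into which its edges can be partitioned, over all topological orders. It is at most the page-number, so Theorem~\ref{thm:upper} applies to it. We bound it from below with the thick rainbows of~\cite{HMP}.

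\begin{corollary}\label{cor:mixed}
There are $st$-planar graphs with at most $n$ vertices whose mixed page-number is $\Omega(\sqrt{\log n/\log\log n})$.
\end{corollary}
\begin{proof}
Let $H_1=G_{2k+1}$. To obtain $H_{j+1}$, take $G_{2k+1}$ and, next to each edge $xy$, place two copies of $H_j$ in series from $x$ to $y$, joined to each other and to $x$ and $y$ by single edges. These graphs are $st$-planar.

We claim that every topological order of $H_j$ has $j$ twists of size $k$, each lying strictly inside all edges of the previous ones. For $j=1$ this follows from Theorem~\ref{thm:lower}. For $j>1$, let $e_1,\dots,e_{2k+1}$ be a twist of the underlying $G_{2k+1}$, ordered by tails. Consider the two copies next to $e_{k+1}$. If the first copy ends before the head of $e_1$, it lies inside $e_1,\dots,e_k$. Otherwise the second copy starts after that head and lies inside $e_{k+2},\dots,e_{2k+1}$. The claim follows by induction.

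For $j=k$, a page contains at most one edge of each twist, and a queue contains edges of at most one twist. So these $k^2$ edges need at least $k$ pages and queues in total, while $H_k$ has $k^{O(k^2)}$ vertices.
\end{proof}

\section{Conclusions}\label{sec:concl}

The largest page-number of an $n$-vertex planar poset, and that of an $n$-vertex upward planar graph, both lie between $\Omega(\log n/\log\log n)$ and $O(\log^3n\log\log n)$. This answers the first part of Question~\ref{q:main} in the negative, and the second part up to the exponent of $\log n$.

We have not determined that exponent. The three logarithms in our bound on twists come from the number of levels, from the union bound in Property~\ref{p:touch}, and from the number of links on a trajectory. Can these costs be made to add up rather than multiply, so that $\log^{1+o(1)}n$ pages always suffice?

\end{document}
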